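\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\def\R{{\mathbb R}}
\def\cI{{\mathcal I}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\tr{\operatorname{tr}}
\def\codim{\operatorname{codim}}

\begin{document}


\title[Quadratic surfaces and model surfaces]
{Convolution estimates for quadratic surfaces and model surfaces of every codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all the $L^p\to L^q$ convolution estimates, endpoints included, for an arbitrary quadratic surface. For every $k<d$ we also characterize and construct the $k$-surfaces in $\R^d$ with the largest possible range of such estimates.
\end{abstract}

\maketitle

Fix $1\le k<d$, put $l=d-k$, and let $B$ be the closed unit ball in $\R^k$. Given a smooth map $\Phi:\R^k\to\R^l$, write $\gamma(t)=(t;\Phi(t))$, and let $\mu$ be the measure on $S=\gamma(B)$ which is the image of Lebesgue measure. The {\it type set} of $S$ consists of the points $(1/p,1/q)\in[0,1]^2$ for which
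\begin{equation}\label{conv}
\|\mu*f\|_{L^q(\R^d)}\le C\,\|f\|_{L^p(\R^d)}.
\end{equation}
It is convex, symmetric under duality, and contained in the triangle $\Delta(k,d)$ with vertices $(0,0)$, $(1,1)$, and $\big(d/(d+l),l/(d+l)\big)$. Put $\sigma=1/p-1/q$ and denote Lebesgue measure by $|\cdot|$. Oberlin \cite{O1} observed that \eqref{conv} implies
\begin{equation}\label{ob}
\mu(K)\le C\,|K|^{\sigma}\quad\text{for all compact convex }K\subset\R^d .
\end{equation}
List the nonconstant monomials in $k$ variables by increasing degree, let $n_1\le\dots\le n_d$ be the degrees of the first $d$ of them, and set $Q=n_1+\dots+n_d$. By Theorem 1 of Gressman \cite{G2}, \eqref{ob} forces $\sigma\le k/Q$. So the type set lies in
$$
\cT^*(k,d)=\{(1/p,1/q)\in\Delta(k,d):\ \sigma\le k/Q\},
$$
which is the convex hull of $(0,0)$, $(1,1)$, $(d/Q,l/Q)$, and $(1-l/Q,1-d/Q)$.

We call $S$ a {\it model surface} if its type set contains the interior of $\cT^*(k,d)$. The term comes from Oberlin \cite{O2}, who takes the $\Phi_j$ to be homogeneous polynomials and uses a region $\cT(k,d)$ defined by a necessary condition of Ricci \cite{R}. The two regions coincide when $n_d\le3$, that is, when $d<\binom{k+3}{3}$. For larger $d$ the region $\cT^*(k,d)$ is strictly smaller, so no surface attains $\cT(k,d)$.

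\medskip
\noindent{\bf Earlier results:}

(i) Let $l\le k$ and $\Phi(t)=\sum_{i=1}^k t_i^2c_i$, where any $l$ of the vectors $c_i\in\R^l$ are independent. Then $S$ is a model surface \cite{O2}, and a restricted strong type estimate holds at the remaining vertex of $\Delta(k,d)$ \cite{G3}. Other quadratic examples are in \cite{DG} and \cite{R}.

(ii) For polynomial $\Phi$ and $q=dp/l$, the estimate \eqref{conv} is equivalent to an integral testing condition \cite{G4}. This line of exponents carries an edge of $\Delta(k,d)$.

(iii) When $n_d=2$, model surfaces are characterized in \cite{G5} and \cite{G6}, with the endpoint estimate if $\Phi$ is a polynomial. These papers treat general Radon-like transforms, and \cite{G6} also proves weighted estimates on the line in (ii) which involve derivatives of higher order.

(iv) Endpoint estimates for the affine measure are known for polynomial curves (\cite{Sto}, following \cite{C}) and for polynomial hypersurfaces (\cite{G1}, following \cite{O1}).

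\medskip
Our first result removes every hypothesis from (i) except that $\Phi$ be quadratic, and it covers all $p$ and $q$. An {\it ellipsoid} will be the image of $B$ under an invertible linear map. If $L:\R^k\times\R^k\to\R^l$ is bilinear and $U,V$ are ellipsoids, $L(U,V)$ denotes the convex hull of $\{L(u,v):u\in U,\ v\in V\}$.

\medskip
\noindent{\bf Theorem 1.} {\it Let $\Phi(t)=L(t,t)$, where $L$ is any symmetric bilinear map. For $1\le p<q\le\infty$ the best constant in \eqref{conv} is comparable, with constants depending only on $d$, to
\begin{equation}\label{test}
\sup\frac{|U|^{1/p'}\,|V|^{1/q}}{|L(U,V)|^{\sigma}},
\end{equation}
the supremum being over all ellipsoids $U,V\subset B$. The type set is either the diagonal or a closed polygon with rational vertices, and it is given by \eqref{newton} below.}

\medskip
For the surfaces of \cite{O2} the answer is explicit.

\medskip
\noindent{\bf Corollary.} {\it Let $\Phi(t)=\sum_{i=1}^kt_i^2c_i$, where $c_1,\dots,c_k$ span $\R^l$, and put
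$$
\theta=\min_H\frac{\#\{i:c_i\notin H\}}{\codim H},
$$
where $H$ runs over the subspaces of $\R^l$ other than $\R^l$. The type set is the closed triangle with vertices $(0,0)$, $(1,1)$, and $\big(\frac{\theta+1}{\theta+2},\frac1{\theta+2}\big)$. In particular, $S$ is a model surface if and only if each subspace of dimension $j$ contains at most $jk/l$ of the $c_i$.}

\medskip
If $\theta<k/l$, this triangle meets the line in (ii) only at the origin.

Next we consider arbitrary $k$ and $d$. For an ellipsoid $M$, let $\Gamma_t(M)$ be the largest value of $|\det(\xi_1,\dots,\xi_d)|$, where $\xi_j$ is the derivative $D^{n_j}\gamma(t)$ evaluated on any $n_j$ vectors from $M$. Put
$$
\rho(t)=\inf_M\ \Gamma_t(M)^{k/Q}/|M| .
$$
Up to bounded factors, $\rho(t)\,dt$ is the affine measure constructed in \cite{G2}. It is shown there that any measure on the surface which satisfies \eqref{ob} with $\sigma=k/Q$ is dominated by a multiple of this one. Thus the weight in (a) below is as large as possible.

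\medskip
\noindent{\bf Theorem 2.} {\it Let $1\le k<d$.

{\rm(a)} If $\Phi$ is a polynomial of degree at most $N$, then
$$
\Big\|\int_{\R^k}f\big(\cdot-\gamma(t)\big)\rho(t)\,dt\Big\|_{L^{Q/l}(\R^d)}\le C(d,N)\,\|f\|_{L^{Q/d}(\R^d)} .
$$

{\rm(b)} A smooth $S$ is a model surface if and only if $\inf_B\rho>0$. If this holds and $\Phi$ is a polynomial, the type set is all of $\cT^*(k,d)$.

{\rm(c)} There are homogeneous polynomials $\Phi_1,\dots,\Phi_l$ for which the type set is $\cT^*(k,d)$.}

\medskip
When $n_d=2$, part (b) is another form of (iii). Part (a) lies on the line in (ii), and it may also be accessible from the weighted estimates of \cite{G6} by way of \eqref{iso} below.

The last result finds the largest possible $\sigma$ for a class of surfaces of arbitrary degree, with no nondegeneracy assumption.

\medskip
\noindent{\bf Theorem 3.} {\it Let $\Phi_1,\dots,\Phi_l$ be linearly independent homogeneous polynomials of degrees at least $2$ whose first partial derivatives lie in the span of the components of $\gamma$. If $1\le p<2$ and $q=p'$, then \eqref{conv} and \eqref{ob} are equivalent.}

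\medskip
We do not obtain the boundary of $\cT^*(k,d)$ for model surfaces which are merely smooth, a question raised for $n_d=2$ in \cite{G5}. Nor do we find the whole type set of a general degenerate surface of degree three or more.

All three theorems will be reduced to one auxiliary estimate, for which we need some notation. If $e_1,\dots,e_k$ is a basis with determinant $\pm1$, we say that $U=\{\sum s_iu_ie_i:|s|\le1\}$ has {\it axes} $u_i>0$ in that basis. Any two ellipsoids $U,V$ have axes $u_i,v_i$ in a common basis. Their geometric mean $U\#V$ is the ellipsoid with axes $(u_iv_i)^{1/2}$. This operation does not depend on the basis and commutes with linear maps, and $|U\#V|^2=|U||V|$. A comparison of support functions shows that $U\#V\subset B$ if $U,V\subset B$. For a set $\cI$ of $d$ nonzero multi-indices put
$$
\delta_\cI(t)=\big|\det\big(\partial^\alpha\gamma(t)\big)_{\alpha\in\cI}\big|,
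$$
the derivatives being taken along the basis in use.

Now let $\gamma$ be a polynomial of degree at most $N$. Its osculating spaces are
$$
O_n(t)=\operatorname{span}\{\partial^\alpha\gamma(t):1\le|\alpha|\le n\},
$$
and we put $d_n(t)=\dim O_n(t)-\dim O_{n-1}(t)$. The space $O_N$ does not depend on $t$. If it is not $\R^d$, set $J_t=0$. Otherwise let $J_t(U,V)$ be the largest absolute value of a $d\times d$ determinant having, for each $n$, exactly $d_n(t)$ columns of the form
\begin{equation}\label{col}
D^n\gamma(t)(u,v^1,\dots,v^{n-1}),\qquad u\in U,\quad v^1,\dots,v^{n-1}\in V .
\end{equation}
The vectors may vary from column to column. Expanding by multilinearity in a common basis for $U$ and $V$ gives
\begin{equation}\label{J}
J_t(U,V)\approx\max_\cI\ \delta_\cI(t)\prod_{\alpha\in\cI}\Big(v^\alpha\max_{i:\,\alpha_i>0}\frac{u_i}{v_i}\Big).
\end{equation}
Here $\cI$ has $d_n(t)$ elements of order $n$ for each $n$, and the constants depend only on $d$ and $N$. Finally, put $W_t(U,V)=J_t(U,V)/|U|$.

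\medskip
\noindent{\bf Proposition.} {\it Let $1\le p<q\le\infty$, let $R>0$, and let $w\ge0$ be measurable on $RB$. Suppose that
\begin{equation}\label{hyp}
w(t)\,|U|^{1/p'}|V|^{1/q}\le\max\{W_t(U,V),\,W_t(V,U)\}^{\sigma}
\end{equation}
for all $t\in RB$ and all ellipsoids $U,V\subset RB$. Then, for nonnegative $f$ and $g$,
\begin{equation}\label{aux}
\int_{\R^d}\int_{RB}f(x)\,g\big(x+\gamma(t)\big)\,w(t)\,dt\,dx\le C(d,N)\,\|f\|_p\,\|g\|_{q'} .
\end{equation}}

As in \cite{G4}, the proof rests on Guth's visibility lemma \cite{Gu}. We apply that lemma to both $f$ and $g$, and cut down the ellipsoids it provides by using the derivative of the osculating flag. We also confine them to a fixed ball, as is done for Kakeya inequalities in \cite{Gu} and \cite{Z}. This is what allows exponents off the line in (ii). We postpone the proof and first deduce the theorems.

\medskip
\noindent{\it Proof of Theorem 1:} Suppose that \eqref{test} is finite. Then the values of $L$ span $\R^l$, so $d_1=k$ and $d_2=l$. The columns \eqref{col} are $(u;2L(t,u))$ and $(0;2L(u,v))$. The volume of the convex hull of a symmetric compact set is comparable to the largest determinant of its elements. Hence $W_t(U,V)\approx|L(U,V)|$, and the Proposition, with $R=1$ and constant $w$, gives the upper bound.

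For the lower bound, take $U,V\subset B$ and a symmetric convex body $Z\supset L(U,V)$. Put
\begin{align*}
E&=\{(x';x''):x'\in\tfrac12U,\ x''+\Phi(x')\in Z\},\\
F&=\{(y';y''):y'\in\tfrac12V,\ y''-\Phi(y')\in2Z\}.
\end{align*}
If $x\in E$ and $y'\in\frac12V$, then $t=y'-x'\in B$. Since
$$
x''+\Phi(t)-\Phi(y')=x''+\Phi(x')-2L(x',y')\in2Z,
$$
we have $x+\gamma(t)\in F$. Thus $\langle\mu*\chi_E,\chi_F\rangle\gtrsim|U||V||Z|$, while $|E|\approx|U||Z|$ and $|F|\approx|V||Z|$. So the constant in \eqref{conv} is at least $c(d)|U|^{1/p'}|V|^{1/q}|Z|^{-\sigma}$. Now let $Z$ decrease to $L(U,V)$.

To describe the type set we use a Newton polyhedron form of the Hilbert--Mumford criterion, in the manner of \cite{G5} and \cite{G6}. If $U$ has axes $u_i$ in a basis $e$ and $V$ has axes $v_j$ in a basis $e'$, multilinearity gives
\begin{equation}\label{L}
|L(U,V)|\approx\max\big|\det\big(L(e_{i_1},e'_{j_1}),\dots,L(e_{i_l},e'_{j_l})\big)\big|\,u_{i_1}\cdots u_{i_l}\,v_{j_1}\cdots v_{j_l}.
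\end{equation}
Let $\cN(e,e')$ be the convex hull of the sets $(\alpha;\beta)+[0,\infty)^{2k}$, where $u^\alpha v^\beta$ runs over the monomials which occur in \eqref{L} with nonzero coefficient. We claim that \eqref{test} is finite if and only if
\begin{equation}\label{newton}
\frac1\sigma\Big(\frac1{p'},\dots,\frac1{p'};\frac1q,\dots,\frac1q\Big)\in\cN(e,e')\quad\text{for all orthonormal bases }e,e'.
\end{equation}

Suppose that \eqref{newton} fails for some $e,e'$. If $\cN(e,e')$ is empty, then $|L(U,V)|=0$. Otherwise there is a linear functional $(\omega;\omega')$, necessarily with nonnegative entries, whose minimum on $\cN(e,e')$ exceeds its value at the point in \eqref{newton}. With $u_i=\epsilon^{\omega_i}$ and $v_j=\epsilon^{\omega'_j}$, the quotient in \eqref{test} tends to infinity as $\epsilon\to0$.

Suppose instead that \eqref{newton} holds, and fix $e,e'$. The point in \eqref{newton} dominates a convex combination of the exponents $(\alpha;\beta)$, so
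$$
\Big(\prod u_i\Big)^{1/p'}\Big(\prod v_j\Big)^{1/q}\le\big(\max u^\alpha v^\beta\big)^\sigma\qquad(0<u_i,v_j\le1).
$$
The corresponding coefficients in \eqref{L} stay bounded below for all bases near $e,e'$. Every ellipsoid in $B$ has axes at most $1$ in some orthonormal basis, so compactness of $O(k)\times O(k)$ shows that \eqref{test} is finite. This proves the claim.

Only finitely many polyhedra $\cN(e,e')$ can occur. So \eqref{newton} is a finite system of inequalities $a/p'+b/q\ge c\sigma$ with nonnegative integer coefficients. These also hold when $\sigma=0$, and the theorem follows.

\medskip
\noindent{\it Proof of Corollary:} Here $L(x,y)=\sum x_iy_ic_i$, and the triangle is defined by $0\le\sigma\le\theta\min(1/p',1/q)$. Given $H$, let $V=B$, and let $U$ have axes $\epsilon$ for $c_i\notin H$ and $1$ for $c_i\in H$, in the standard basis. Then $|L(U,V)|\lesssim\epsilon^{\codim H}$. So $\sigma\le\theta/p'$ is necessary, and by symmetry so is $\sigma\le\theta/q$.

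For sufficiency it is enough to show that
\begin{equation}\label{diag}
|L(U,V)|\gtrsim(|U||V|)^{1/\theta}\qquad(U,V\subset B).
\end{equation}
Let $R_i$ change the sign of the $i$th coordinate, so that $L(R_iU,R_iV)=L(U,V)$. Apply \eqref{L} with a common basis for $U,R_iU$ and a common basis for $V,R_iV$. This gives
$$
|L(U\#R_iU,\,V\#R_iV)|\lesssim|L(U,V)| .
$$
The new ellipsoids lie in $B$ and have the same volumes as the old ones. They are invariant under $R_i$, and under any $R_j$ which preserved the old ones. After $k$ such steps we may assume that $U$ and $V$ have axes $u_i,v_i$ in the standard basis.

Put $z_i=u_iv_i\le1$. Go through the $c_i$ in order of decreasing $z_i$, keeping each one which is not in the span of its predecessors. This produces a basis $\{c_i:i\in T\}$ of $\R^l$. If $H_\lambda=\operatorname{span}\{c_i:z_i\ge\lambda\}$, then
$$
\#\{i\in T:z_i<\lambda\}=\codim H_\lambda\le\theta^{-1}\#\{i:z_i<\lambda\}.
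$$
Integrating against $d\lambda/\lambda$ over $(0,1)$ gives $\prod_{i\in T}z_i\ge(\prod_{i=1}^kz_i)^{1/\theta}$. With \eqref{L}, this proves \eqref{diag}.

\medskip
\noindent{\it Proof of Theorem 2:} Put $m=n_d$, and call $\cI$ {\it minimal} if its elements have orders $n_1,\dots,n_d$. A minimal set contains every nonzero multi-index of order less than $m$. If $M$ has axes $a_i$, then
\begin{equation}\label{Gamma}
\Gamma_t(M)\approx\max_{\cI\text{ minimal}}\ \delta_\cI(t)\prod_{\alpha\in\cI}a^\alpha .
\end{equation}

Part (a) will follow from the inequality
\begin{equation}\label{iso}
J_t(U,V)\ge c(d,N)\,\rho(t)^{Q/k}\,|U|^{d/k}\,|V|^{(Q-d)/k},
\end{equation}
valid for all ellipsoids. Indeed, if $p=Q/d$ and $q=Q/l$, then $\sigma=k/Q$, and \eqref{iso} gives $W_t(V,U)^\sigma\gtrsim\rho(t)|U|^{1/p'}|V|^{1/q}$. So the Proposition applies, with $w$ a fixed multiple of $\rho$, for every $R$.

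To prove \eqref{iso} we may assume that $\rho(t)>0$. Then $\delta_\cI(t)\ne0$ for some minimal $\cI$, so the sets in \eqref{J} are exactly the minimal ones. Both sides of \eqref{iso} are homogeneous of degree $d$ under dilation of $U$, so we may also assume that $|U|=|V|$. The numbers $r_i=u_i/v_i$ then have product $1$, and by symmetry $\prod_{|\alpha|=n}r^\alpha=1$ for every $n$. Hence, for minimal $\cI$,
$$
\prod_{\alpha\in\cI}\ \max_{i:\,\alpha_i>0}r_i\ \ge\ \prod_{\alpha\in\cI}r^{\alpha/|\alpha|}=\prod_{\alpha\in\cI}r^{\alpha/m}.
$$
Let $M$ have axes $v_ir_i^{1/m}$. Then $|M|=|V|$, and \eqref{J} and \eqref{Gamma} give $J_t(U,V)\gtrsim\Gamma_t(M)\ge(\rho(t)|M|)^{Q/k}$. This is \eqref{iso}.

For (b), consider the following condition.

\smallskip
$(\dagger)$ For each $t\in B$ and each orthonormal basis, $(Q/k,\dots,Q/k)$ lies in the convex hull of the points $\sum_{\alpha\in\cI}\alpha$ with $\cI$ minimal and $\delta_\cI(t)\ne0$.

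\smallskip
\noindent We show that both assertions in (b) are equivalent to $(\dagger)$.

Suppose that $(\dagger)$ fails at $t_0$ for some basis. All the points in question have coordinate sum $Q$. So there is $\omega\in\R^k$ with $\sum\omega_i=0$ such that $\sum_{\alpha\in\cI}\alpha\cdot\omega>0$ whenever $\cI$ is minimal and $\delta_\cI(t_0)\ne0$. We may take $|\omega_i|<1/(Q+1)\le1/4$. Let $M$ have axes $a_i=\epsilon^{1+\omega_i}$, so that $|M|\approx\epsilon^k$. By Taylor's formula, $\gamma(t_0+M)-\gamma(t_0)$ lies within $O(\epsilon^{Q+1})$ of
\begin{equation}\label{zono}
K_0=\sum_{\alpha}\,[-1,1]\,a^\alpha\partial^\alpha\gamma(t_0),\qquad\text{and}\qquad|K_0|\lesssim\max_\cI\ \delta_\cI(t_0)\prod_{\alpha\in\cI}a^\alpha .
\end{equation}
Here $1\le|\alpha|\le2Q$, and $\cI$ is any set of $d$ such multi-indices. A set which is not minimal has total order at least $Q+1$. So every term in the maximum is $O(\epsilon^{Q+\eta})$ for some $\eta\in(0,1)$. By \eqref{Gamma}, $\rho(t_0)=0$.

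Moreover, $\gamma(t_0+M)$ lies in a convex set $K$ with $|K|\lesssim\epsilon^{Q+\eta}$. The square of the longest axis of $M$ is negligible compared with the shortest. Therefore $\mu(K)\ge|B\cap(t_0+M)|\gtrsim\epsilon^k$, even if $t_0\in\partial B$. Now \eqref{ob} forces $\sigma\le k/(Q+\eta)$, and $S$ is not a model surface.

Suppose next that $(\dagger)$ holds. For each $t$ and each orthonormal basis, the largest of the monomials in \eqref{Gamma} with $\delta_\cI(t)\ne0$ is at least $(\prod a_i)^{Q/k}$. These nonzero coefficients stay bounded below when the basis and the $m$-jet of $\gamma$ are perturbed. By compactness there is $c>0$ such that $\rho\ge c$ for every $m$-jet within distance $c$ of an $m$-jet of $\gamma$ on $B$. In particular $\inf_B\rho>0$. If $\Phi$ is a polynomial, then (a), duality, and interpolation with the trivial estimates for $p=q$ give \eqref{conv} on all of $\cT^*(k,d)$.

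For smooth $\Phi$ we approximate by polynomials, following \cite{G5}. Replace $\mu$ by a larger measure whose density in $t$ is smooth and supported in a small neighborhood of $B$. There the derivatives of $\gamma$ of orders $1$ to $m$ span $\R^d$, so $|\widehat\mu(\xi)|\lesssim|\xi|^{-1/m}$ (\cite{S}, Chapter VIII, \S3.2). If $\phi_j$, $j\ge0$, are the usual Littlewood--Paley kernels, convolution with $\mu*\phi_j$ thus has norm $O(2^{-j/m})$ on $L^2$.

Fix $N\ge m$ and cover the support of the density by $O_N(2^{jk/N})$ balls of radius $c_N2^{-j/N}$. If $c_N$ is small, then on each ball the Taylor polynomial of $\gamma$ of degree $N$ is within $2^{-j}$ of $\gamma$ and has $\rho\ge c$. Let $\nu$ be the image of Lebesgue measure on the ball under this polynomial. By (a), the measures $\nu$ satisfy \eqref{conv} on $\cT^*(k,d)$, uniformly in $j$. Also
$$
|\mu*\phi_j|\lesssim\sum_\nu\nu*\Psi_j,\qquad\Psi_j(x)=2^{jd}(1+2^j|x|)^{-d-1}.
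$$
So convolution with $\mu*\phi_j$ has norm $O_N(2^{jk/N})$ throughout $\cT^*(k,d)$. Each interior point lies on an open segment from $(\frac12,\frac12)$ to a point of $\cT^*(k,d)$. Interpolating along it, with $N$ large, gives bounds which are summable in $j$. This proves (b).

For (c) we need homogeneous $\Phi_j$ with $\inf_B\rho>0$. Surfaces with positive affine density were found in \cite{G2} by means of tight frames, and what follows is a version of that construction. Let $r=\#\{j:n_j=m\}$, and note that $m\ge2$. Give the forms of degree $m$ the inner product $\langle P,P'\rangle=P(\partial)P'$. Then monomials are orthogonal, and $t_i\partial_j$ is adjoint to $t_j\partial_i$.

Cyclic permutation of the variables divides the monomials other than $t_1^m,\dots,t_k^m$ into orbits of size at most $k$. Choose a union of orbits with $r-s$ elements, where $0\le s\le k$. Choose also an $s$-dimensional subspace of $\operatorname{span}\{t_1^m,\dots,t_k^m\}$ whose orthogonal projection has constant diagonal. (Every real symmetric matrix is orthogonally similar to one with constant diagonal.) Together these span a space with an orthonormal basis $P_1,\dots,P_r$. Let $\Pi$ be the orthogonal projection onto it.

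By construction, $\tr(\Pi\,t_i\partial_i)$ does not depend on $i$. If $i\ne j$, then $t_i\partial_j$ takes each monomial to a multiple of a different one, and it never takes one pure power to another. Hence $\tr(\Pi\,t_i\partial_j)=0$. Let $X$ be a symmetric $k\times k$ matrix with trace zero. Then $P\circ e^X=e^{\widetilde X}P$, where $\widetilde X=\sum X_{ij}t_i\partial_j$ is self-adjoint and $\tr(\Pi\widetilde X)=0$. Jensen's inequality on the $r$th exterior power gives
\begin{equation}\label{wedge}
\|(P_1\circ e^X)\wedge\dots\wedge(P_r\circ e^X)\|\ge\exp\tr(\Pi\widetilde X)=1 .
\end{equation}

Take for the components of $\gamma$ all the monomials of degrees $1$ to $m-1$, followed by $P_1,\dots,P_r$. The ellipsoid $M=e^XB$ has axes $1$ in the basis formed by the columns of $e^X$. For minimal $\cI$, the matrix defining $\delta_\cI(t)$ is block triangular. Its diagonal blocks of degree less than $m$ have nonzero determinants independent of $t$ and $X$. As $\cI$ varies, the determinants of the last block are fixed nonzero multiples of the coordinates of the wedge product in \eqref{wedge}. So $\Gamma_t(M)\gtrsim1$. Every ellipsoid is a dilate of such an $M$, and therefore $\rho\gtrsim1$. This completes the proof of Theorem 2.

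\medskip
\noindent{\it Proof of Theorem 3:} Assume \eqref{ob}. Taylor's formula and the hypothesis on the $\Phi_j$ show that $\gamma(t+s)=\gamma(t)+G_t\gamma(s)$ with $G_t$ unipotent. Hence $J_t=J_0$ for all $t$.

Given $U,V\subset B$, let $M=U\#V\subset B$. Then $\gamma(M)$ lies in the set $K_0$ of \eqref{zono}, formed with the axes of $M$, with $t_0=0$, and with all $\alpha\ne0$. The vector $\partial^\alpha\gamma(0)$ is supported on the components of degree $|\alpha|$. So only the sets $\cI$ allowed in \eqref{J} can have $\delta_\cI(0)\ne0$, and $|K_0|\lesssim J_0(M,M)$. Since $\max(u_i/v_i)\max(v_i/u_i)\ge1$ for any nonempty set of indices, \eqref{J} also gives $J_0(M,M)^2\lesssim J_0(U,V)J_0(V,U)$. Therefore
$$
(|U||V|)^{1/2}=|M|\le\mu(K_0)\lesssim\big(|U||V|\,W_0(U,V)\,W_0(V,U)\big)^{\sigma/2}.
$$
As $(1-\sigma)/2=1/p'=1/q$, this implies \eqref{hyp} with $R=1$ and $w$ a positive constant. So \eqref{conv} holds.

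\medskip
\noindent{\it Proof of Proposition:} We use the visibility lemma in the form proved by Gressman (\cite{G4}, Lemma 1).

\smallskip
{\it Let $\psi\ge0$ be a compactly supported Borel function on $\R^d$ with integral $1$. There is a Borel field $A(x)$ of $d\times d$ matrices, with $|\det A|=\psi$ almost everywhere, which has the following property. Let $1\le j<d$, and let $\Sigma$ be the set where the polynomials $\pi_1,\dots,\pi_{d-j}$ vanish and have independent gradients. Then
\begin{equation}\label{vis}
\int_\Sigma|A(x)\tau_1\wedge\dots\wedge A(x)\tau_j|\,d\cH^j(x)\le C(d)\prod_i\deg\pi_i ,
\end{equation}
where $\tau_1,\dots,\tau_j$ is an orthonormal basis of $T_x\Sigma$.}

\smallskip
\noindent(In the notation of \cite{G4}, $A=\widetilde\psi^{1/d}\Omega^{-1}$ on a box containing the support of $\psi$, where $\Omega$ has columns $\omega_i^x$, and $A=0$ elsewhere. The integrand is written there with normal vectors. The two expressions agree by Jacobi's identity for complementary minors, because $|\det\Omega|=1$.)

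We need to be able to add rational functions to \eqref{vis}.

\medskip
\noindent{\bf Lemma 1.} {\it Let $A$ satisfy \eqref{vis} and let $G\subset\R^k$ be open. Let $h=(h_1,\dots,h_b)$, where each $h_i$ is a quotient of polynomials of degree at most $b$, with nonvanishing denominator and $|h_i|\le1$ on $G$. Fix $z\in\R^d$ and a sign $\pm$, and let $\Lambda(t)$ be the matrix whose rows are those of $A(z\pm\gamma(t))D\gamma(t)$ and those of $Dh(t)$. Then
$$
\int_G\det\big(\Lambda(t)^T\Lambda(t)\big)^{1/2}\,dt\le C(d,N,b).
$$}

\noindent{\it Proof of Lemma 1:} By the Cauchy--Binet formula it suffices to bound the integral of the absolute value of each $k\times k$ minor of $\Lambda$. Consider a minor which uses $j$ rows of $Dh$, say the first $j$. It vanishes unless $dh_1,\dots,dh_j$ are independent. Where they are independent, it is at most $|dh_1\wedge\dots\wedge dh_j|$ times the $(k-j)$-dimensional Jacobian of $A\,D\gamma$ on their common kernel. By the coarea and area formulas, its integral is at most
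$$
\int_{[-1,1]^j}\int_{\Sigma_s}|A(x)\tau_1\wedge\dots\wedge A(x)\tau_{k-j}|\,d\cH^{k-j}(x)\,ds .
$$
Here $\Sigma_s$ is the image under $t\mapsto z\pm\gamma(t)$ of the regular part of the level set $\{t\in G:h_1=s_1,\dots,h_j=s_j\}$.

The $l$ equations of the graph and the $j$ equations $h_i=s_i$, with denominators cleared, give $l+j$ polynomials of bounded degree. They vanish on $\Sigma_s$ and have independent gradients there. So the inner integral is bounded, by \eqref{vis} if $j<k$ and by B\'ezout's theorem if $j=k$. The lemma follows.

\medskip
We may assume that $O_N=\R^d$, since otherwise \eqref{hyp} gives $w=0$. Working over the field of rational functions, choose a set $\cI$ of $d$ multi-indices such that, for each $n$, the $\partial^\alpha\gamma$ with $\alpha\in\cI$ and $|\alpha|\le n$ form a basis for the span of all derivatives of orders $1$ to $n$. Let $G$ be the set of interior points of $RB$ where $\delta_\cI\ne0$. It has full measure in $RB$, and for $t\in G$ the chosen derivatives form bases of the spaces $O_n(t)$.

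For a constant invertible matrix $A$, let $P^A_n(t)$ be the orthogonal projection onto $AO_n(t)$. Let $h^A(t)$ be the vector which lists the coordinates of $t/R$ and the entries of $P^A_1(t),\dots,P^A_N(t)$. For singular $A$ put $h^A=h^I$. The projection onto the column space of an injective matrix $C$ is $C(C^TC)^{-1}C^T$. So $h^A$ satisfies the hypotheses of Lemma 1, with $b$ depending only on $d$ and $N$.

\medskip
\noindent{\bf Lemma 2.} {\it Let $t\in G$ and let $A$ be a constant matrix. If $|A\,D\gamma(t)u|\le1$ for all $u\in U$ and $|Dh^A(t)v|\le1$ for all $v\in V$, then
$$
|\det A|\,J_t(U,V)\le1 .
$$}

\noindent{\it Proof of Lemma 2:} We may assume that $A$ is invertible. Write $P_n=P_n^A$ and $P_0=0$. Fix $u\in U$ and $v^1,v^2,\ldots\in V$, and define functions on $G$ by
$$
\xi_n=A\,D^n\gamma\,(u,v^1,\dots,v^{n-1}),\qquad\eta_n=(I-P_{n-1})\xi_n .
$$
The difference $\xi_n-\eta_n$ is a combination, with smooth coefficients, of the $A\partial^\alpha\gamma$ with $1\le|\alpha|<n$. Its derivatives therefore lie in $AO_n$. Using this, and then differentiating the identity $\eta_n=P_n\eta_n$, we get
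$$
\eta_{n+1}=(I-P_n)\partial_{v^n}\xi_n=(I-P_n)\partial_{v^n}\eta_n=(\partial_{v^n}P_n)\eta_n .
$$
At the point $t$ we have $|\eta_1|\le1$ and $\|\partial_{v^n}P_n\|\le1$. Hence $|\eta_n(t)|\le1$ for all $n$.

Now multiply any of the matrices in the definition of $J_t(U,V)$ by $A$. In an orthonormal basis adapted to the flag $AO_1(t)\subset AO_2(t)\subset\cdots$, the product is block triangular with square diagonal blocks. The columns of those blocks are vectors of the form $\eta_n(t)$. Hadamard's inequality completes the proof of the lemma.

\medskip
We can now prove \eqref{aux}. Both $p$ and $q'$ are finite, so we may take $f$ and $g$ to be compactly supported Borel functions with $\|f\|_p=\|g\|_{q'}=1$. Let $A$ and $A'$ be the fields which the visibility lemma gives for $f^p$ and $g^{q'}$. Changing $f$ and $g$ on null sets, which does not affect \eqref{aux}, we may assume that $|\det A|=f^p$ and $|\det A'|=g^{q'}$ everywhere.

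For $x\in\R^d$, $t\in G$, and $y=x+\gamma(t)$, define
\begin{align*}
U&=\{u:\ |A(x)D\gamma(t)u|^2+|Dh^{A'(y)}(t)u|^2\le1\},\\
V&=\{v:\ |A'(y)D\gamma(t)v|^2+|Dh^{A(x)}(t)v|^2\le1\}.
\end{align*}
In $Dh$ the matrix in the superscript is held fixed. Since $h$ includes the coordinates of $t/R$, these are ellipsoids contained in $RB$. Lemma 1 shows that $\int_G|U|^{-1}dt\lesssim1$ when $y$ is fixed, and that $\int_G|V|^{-1}dt\lesssim1$ when $x$ is fixed. So the functions
$$
X=\frac{f(x)^p}{|V|},\qquad Y=\frac{g(y)^{q'}}{|U|}
$$
satisfy
\begin{equation}\label{XY}
\int_{\R^d}\int_G(X+Y)\,dt\,dx\le C(d,N).
\end{equation}
On the other hand, Lemma 2 gives
$$
f(x)^p\,|U|\,W_t(U,V)\le1,\qquad g(y)^{q'}\,|V|\,W_t(V,U)\le1 .
$$

Suppose that $f(x)g(y)>0$. If the maximum in \eqref{hyp} is $W_t(U,V)$, then, since $\sigma+1/p'=1/q'$,
$$
f(x)g(y)w(t)\le f(x)^{1-p\sigma}g(y)\,|U|^{-1/q'}|V|^{-1/q}=X^{1/q}\,Y^{1/q'}.
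$$
If it is $W_t(V,U)$, then in the same way
$$
f(x)g(y)w(t)\le f(x)g(y)^{1-q'\sigma}|U|^{-1/p'}|V|^{-1/p}=X^{1/p}\,Y^{1/p'}.
$$
In both cases $f(x)g(y)w(t)\le X+Y$. Now \eqref{XY} gives \eqref{aux}, which proves the Proposition and with it the theorems.

\begin{thebibliography}{Sto}

\bibitem[C]{C} M. Christ, {\it Convolution, curvature, and combinatorics: a case study}, Internat. Math. Res. Notices (1998), 1033--1048.

\bibitem[DG]{DG} S. W. Drury and K. Guo, {\it Convolution estimates related to surfaces of half the ambient dimension}, Math. Proc. Cambridge Philos. Soc. {\bf 110} (1991), 151--159.

\bibitem[G1]{G1} P. T. Gressman, {\it Uniform sublevel Radon-like inequalities}, arXiv:1010.0661.

\bibitem[G2]{G2} P. T. Gressman, {\it On the Oberlin affine curvature condition}, Duke Math. J. {\bf 168} (2019), 2075--2126.

\bibitem[G3]{G3} P. T. Gressman, {\it $L^p$-improving estimates for Radon-like operators and the Kakeya--Brascamp--Lieb inequality}, arXiv:2008.01886.

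\bibitem[G4]{G4} P. T. Gressman, {\it Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.

\bibitem[G5]{G5} P. T. Gressman, {\it Local curvature of maximally nondegenerate Radon-like transforms}, arXiv:2303.03325.

\bibitem[G6]{G6} P. T. Gressman, {\it Generalized sublevel estimates for form-valued functions and related results for Radon-like transforms}, arXiv:2407.18860.

\bibitem[Gu]{Gu} L. Guth, {\it The endpoint case of the Bennett--Carbery--Tao multilinear Kakeya conjecture}, Acta Math. {\bf 205} (2010), 263--286.

\bibitem[O1]{O1} D. M. Oberlin, {\it Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. {\bf 129} (2000), 517--526.

\bibitem[O2]{O2} D. M. Oberlin, {\it Convolution estimates and model surfaces of low codimension}, J. Fourier Anal. Appl. {\bf 14} (2008), 484--491; arXiv:0706.3217.

\bibitem[R]{R} F. Ricci, {\it $L^p$--$L^q$ boundedness for convolution operators defined by singular measures in $\R^n$}, Boll. Un. Mat. Ital. A (7) {\bf 11} (1997), 237--252.

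\bibitem[S]{S} E. M. Stein, {\it Harmonic Analysis}, Princeton University Press, 1993.

\bibitem[Sto]{Sto} B. Stovall, {\it Endpoint $L^p\to L^q$ bounds for integration along certain polynomial curves}, J. Funct. Anal. {\bf 259} (2010), 3205--3229.

\bibitem[Z]{Z} P. Zorin-Kranich, {\it Kakeya--Brascamp--Lieb inequalities}, arXiv:1807.09604.

\end{thebibliography}

\end{document}
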